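\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\vb}{\mathbf b}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Hadamard Quotients of D-finite Power Series}
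\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the termwise quotient of two D-finite power series with algebraic
coefficients is D-finite if and only if its first $N$ coefficients have a common
denominator of size at most $\exp(N^{1+o(1)})$. This extends the Hadamard quotient
theorem of Pourchet and van der Poorten to D-finite series and proves, over number
fields, three conjectures made by Dimitrov in 2013.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The termwise product of two power series goes back to Hadamard's work on the
multiplication of singularities~\cite{Hadamard}, and it preserves rationality.
Termwise division does not, as the series $\sum x^n/(n+1)$ and
$\sum x^n/(2^{n+1}-1)$ show. In both examples infinitely many primes occur in the
denominators, and Pisot conjectured that this is the only obstruction.

Division by $n$ was treated by P\'olya~\cite{Polya} in 1921, and division by a
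polynomial in $n$ by Cantor~\cite{Cantor} in 1965. Pourchet~\cite{Pourchet} outlined
a proof of the general case in 1979, and van der Poorten~\cite{Poorten} completed it
in 1988 (see~\cite{Rumely} for a detailed account).

\begin{theorem}[Pourchet and van der Poorten, 1988]\label{T:hqt}
Let $\sum f(n)x^n$ and $\sum g(n)x^n$ be rational power series over a field of
characteristic zero. If the quotients $f(n)/g(n)$ with $g(n)\ne0$ lie in a finitely
generated ring, then there is a rational series $\sum u(n)x^n$ such that
$u(n)=f(n)/g(n)$ whenever $g(n)\neq0$.
\end{theorem}

In 2002, Corvaja and Zannier~\cite{CZ} used the Subspace Theorem to treat the case
in which only infinitely many of the quotients are assumed to lie in the ring.

A power series is \emph{D-finite} if it solves a nonzero linear differential
equation with polynomial coefficients. Equivalently, its coefficient sequence is
\emph{P-recursive}, that is, it solves a nonzero linear recurrence with polynomial
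coefficients. This class is also closed under termwise products~\cite{Stanley}, but
much less is known about quotients. Andr\'e~\cite[VIII.1.3]{Andre} extended
P\'olya's theorem to algebraic series in 1989, and van der Put and
Singer~\cite[Chap.~4]{PS} determined in 1997 the P-recursive sequences whose
reciprocals are P-recursive. Say that a series $\sum u(n)x^n$ over a number field
has \emph{finite height} if the logarithmic Weil height of $(1:u(0):\dots:u(N))$ is
$O(N)$. The D-finite series of finite height are Siegel's \emph{G-functions}. The
following statements are the number field cases of Conjectures 1.8(i), 1.1 and
1.8(iv) of~\cite{Dimitrov}.

\begin{conjecture}[Dimitrov, 2013]\label{C:dim}
Let $F=\sum f(n)x^n$ and $G=\sum g(n)x^n$ be power series over a number field, with
$g(n)\neq 0$ for all $n$. Put $u(n)=f(n)/g(n)$ and $H=\sum u(n)x^n$.
\begin{itemize}
\item[(i)] If $F$ and $G$ are G-functions and $H$ has finite height, then $H$ is a
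G-function.
\item[(ii)] If $F$ is algebraic, $G$ is rational, and the $u(n)$ lie in a finitely
generated ring, then $H$ is algebraic.
\item[(iii)] If $F$ is algebraic, $G$ is rational, and $H$ has finite height, then
$\sum P(n)u(n)x^n$ is algebraic for some nonzero $P\in\bQ[z]$ all of whose roots are
rational.
\end{itemize}
\end{conjecture}

Dimitrov proved (ii) when $G$ has, at some place, a unique pole of maximal absolute
value and this pole is simple. He obtained a weaker conclusion for a multiple
dominant pole, and he settled a further case in which $H$ has very small
height~\cite[Theorems 1.4 and 1.7]{Dimitrov}. In all of these results $G$ is
rational. We prove a quotient theorem for arbitrary D-finite series over $\Qb$,
convergent or not.

\begin{theorem}\label{T:main}
Let $\sum f(n)x^n$ and $\sum g(n)x^n$ be D-finite series in $\Qb[[x]]$. Let $D_N$ be
the least positive integer such that $D_Nf(n)/g(n)$ is an algebraic integer for all
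$n\le N$ with $g(n)\neq0$. The following are equivalent.
\begin{itemize}
\item[(i)] There is a D-finite series $\sum u(n)x^n\in\Qb[[x]]$ such that
$u(n)=f(n)/g(n)$ whenever $g(n)\ne0$.
\item[(ii)] $\log D_N=O(N\log N)$.
\item[(iii)] $\log D_N=O(N^{1+\varepsilon})$ for every $\varepsilon>0$.
\end{itemize}
These conditions hold if the quotients lie in a finitely generated subring of~$\Qb$.
\end{theorem}

In particular, if a P-recursive sequence of nonzero integers divides another one
term by term, then the quotient is P-recursive. We will deduce all three parts of
Conjecture~\ref{C:dim}. Dimitrov also poses his questions in positive
characteristic, which we do not treat.

The proof resembles the one by which Bell and Chen~\cite{BC} showed that a D-finite
series with finitely many distinct coefficients is rational. They form an auxiliary
P-recursive sequence whose $n$th term is divisible by $n$ but takes too few values
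to be nonzero often, and they use the fact that the support of a P-recursive
sequence is finite or has bounded gaps. Their theorem was later extended to
coefficients of small height~\cite{BNZ,BNZ2}. Here the role of the modulus $n$ is
played by a long block of consecutive values of the divisor.

Section~\ref{S:prec} collects the algebraic facts and the two zero estimates that we
need. We prove Theorem~\ref{T:main} in Section~\ref{S:proof}, and we apply it to
G-functions and algebraic series in Section~\ref{S:appl}.

\section{P-recursive sequences}\label{S:prec}

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual real or
$p$-adic absolute value of $\bQ$, and let $\omega_v=[K_v:\bQ_v]/[K:\bQ]$. The
product formula says that $\sum_v\omega_v\log|\alpha|_v=0$ for $\alpha\in K^*$. For
a nonzero vector $\vx$ over $K$ we put $|\vx|_v=\max_i|x_i|_v$ and
$h(\vx)=\sum_v\omega_v\log|\vx|_v$. For a number we put $h(\alpha)=h((1,\alpha))$.
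The least common denominator of $\alpha_1,\dots,\alpha_m\in K$ has logarithm at most
$[K:\bQ]\,h((1,\alpha_1,\dots,\alpha_m))$.

Let $\cS$ be the ring of sequences in $\Qb$, two sequences being identified when
they agree for all large $n$. The shift $(\sigma b)(n)=b(n+1)$ is an automorphism of
$\cS$. We embed $k=\Qb(z)$ in $\cS$ by evaluating at $z=n$. An element $b\in\cS$ is
P-recursive exactly when its shifts span a $k$-space of finite dimension $r$, which
we call its \emph{order}. If $b\ne0$, then $b,\sigma b,\dots,\sigma^{r-1}b$ is a
basis of this space, and
\begin{equation}\label{E:rec}
p_0b+p_1\sigma b+\dots+p_r\sigma^rb=0,\qquad p_i\in\cO_K[z],\quad p_0p_r\neq0,
\end{equation}
for some number field $K$, which we may take to contain all the values $b(n)$. For
large $n$ the column vector
\[
\vb(n)=(b(n),\dots,b(n+r-1))^{T}
\]
is nonzero and satisfies $\vb(n+1)=M(n)\vb(n)$, where $M\in\GL_r(K(z))$ is the
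companion matrix of~\eqref{E:rec}. The entries of $M(n)^{\pm1}$ have height
$O(\log n)$. Hence
\begin{equation}\label{E:height}
|h(\vb(n+1))-h(\vb(n))|=O(\log n),\qquad h(b(n))=O(n\log n).
\end{equation}
Each step of the recurrence divides only by $p_r(n)$, so $b(0),\dots,b(N)$ have a
common denominator of size $\exp(O(N\log N))$.

For $q\ge1$ and $j\ge0$, let $\rho_{q,j}$ be the endomorphism of $\cS$ that sends
$b$ to $(b(qn+j))_n$. It maps $k$ onto $k$, and
$\rho_{q,j}\sigma^q=\sigma\rho_{q,j}$. By the standard closure properties, $b$ is
P-recursive if and only if all the $\rho_{q,j}(b)$ with $0\le j<q$ are.

\begin{definition}
A $k$-subalgebra $R$ of $\cS$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $R$ is generated by a finite-dimensional $k$-subspace stable under
$\sigma$;
\item[(b)] the only ideals $I$ of $R$ with $\sigma I\subseteq I$ are $0$ and $R$;
\item[(c)] $R$ is an integrally closed domain with finite divisor class group, and
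$k$ is algebraically closed in its field of fractions.
\end{itemize}
\end{definition}

By (a), we have $\sigma R=R$ and every element of $R$ is P-recursive. The next
proposition comes from the Galois theory of difference equations.

\begin{prop}\label{P:adm}
\leavevmode
\begin{itemize}
\item[(i)] If $R$ is admissible and $q\geq1$, then $0$ and $R$ are its only
$\sigma^q$-stable ideals, each $\rho_{q,j}$ is injective on $R$, and $\rho_{q,j}(R)$
is admissible.
\item[(ii)] If $f,g\in\cS$ are P-recursive, then there is $m\ge1$ such that, for each
$0\le j<m$, some admissible ring contains $\rho_{m,j}(f)$ and $\rho_{m,j}(g)$.
\end{itemize}
\end{prop}

\begin{proof}
If $I\neq0$ is a $\sigma^q$-stable ideal, then $I\cdot\sigma I\cdots\sigma^{q-1}I$ is
a nonzero $\sigma$-stable ideal contained in $I$, so $I=R$. The kernel of
$\rho_{q,j}$ on $R$ is a proper $\sigma^q$-stable ideal, so it is zero. Properties
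(a)--(c) now pass to the image. This proves (i).

For (ii), take the direct sum of the companion systems of $f$ and $g$. We use the
following facts about its Picard--Vessiot ring $R'$, which is generated over $k$ by
the entries and the inverse determinant of a fundamental matrix. It can be realized
inside $\cS$, and it then contains the coordinates of all solutions in
$\cS$~\cite[Proposition~4.1]{PS}. It is a product of domains
$e_0R',\dots,e_{m-1}R'$ without nontrivial $\sigma^m$-stable ideals, and $\sigma$
permutes the idempotents $e_j$ cyclically~\cite[Corollary~1.16]{PS}. As a
$k$-algebra it is isomorphic to $k\otimes_{\Qb}\Qb[\cG]$ for a linear algebraic
group $\cG$~\cite[Theorem~1.13 and Proposition~1.20]{PS}.

The $e_j$ are $m$ nonzero orthogonal idempotents of period $m$. After renumbering,
$e_j$ is therefore the indicator of the class $j$ modulo $m$, and
\[
\rho_{m,j}(R')\cong e_jR'\cong k\otimes_{\Qb}\Qb[\cG^\circ].
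\]
This ring satisfies (a) and (b), and it is smooth and geometrically integral over
$k$. A connected linear algebraic group over $\Qb$ has finite divisor class
group~\cite{FI}. Our ring is a localization of $\Qb[\cG^\circ][z]$, so its class
group is finite too.
\end{proof}

Our first zero estimate makes the bounded gaps lemma of~\cite[Section~2]{BC}
quantitative. Its proof is a discrete form of the argument behind Shidlovskii's
lemma~\cite[Chap.~3]{Shid}.

\begin{lemma}\label{L:gaps}
Let $\delta\in K[z]$ and let $A$ be a $t\times t$ matrix over $K[z]$, all of degree
at most $e$. Suppose that $\vy(n)\in K^t$, $\delta(n)\ne0$ and
$\delta(n)\vy(n+1)=A(n)\vy(n)$ for $n\ge n_0$. Let $P$ be a row vector over $K[z]$
of degree at most $D$. If $P(n)\vy(n)$ vanishes at $t(D+te+1)$ consecutive integers
$n\ge n_0$, then it vanishes for all large~$n$.
\end{lemma}

\begin{proof}
We may assume $P\ne0$. Put $P_0=P$ and $P_{j+1}(z)=P_j(z+1)A(z)$. Then
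$\deg P_j\le D+je$ and
\begin{equation}\label{E:Pj}
P_j(n)\vy(n)=\delta(n)\cdots\delta(n+j-1)\,P(n+j)\vy(n+j).
\end{equation}
Let $m\le t$ be the first index such that $P_m$ lies in the $K(z)$-span of
$P_0,\dots,P_{m-1}$. By induction every $P_j$ lies in this span. The rows
$P_0,\dots,P_{m-1}$ have a nonzero $m\times m$ minor $\Delta$, of degree at most
$t(D+te)$. By Cramer's rule every $\Delta P_j$ is a $K[z]$-linear combination of
these rows.

Among the first $t(D+te)+1$ of the given integers there is an $n$ with
$\Delta(n)\neq0$. By~\eqref{E:Pj}, we have $P_j(n)\vy(n)=0$ for $j<m$, and hence for
all $j$. Using~\eqref{E:Pj} again, we get $P(n+j)\vy(n+j)=0$ for all $j\ge0$.
\end{proof}

The second estimate says that the shifts of a sequence are in general position. We
prove it by Skolem's method, which was applied to P-recursive sequences
in~\cite{BBY} and used to obtain uniform bounds in~\cite{BGS}. Since $z$ is an
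indeterminate, we can keep it away from the singularities of the recurrence
modulo~$p$.

For a finite extension $E$ of $\bQ_p$, let $\cO_E\langle X\rangle$ denote the ring of
power series over $\cO_E$ whose coefficients tend to zero. We need Poonen's
theorem~\cite{Poonen}: if $p$ is odd and
$\phi\in\cO_E\langle X_1,\dots,X_d\rangle^d$ is congruent to the identity modulo
$p$, then there is an element of $\cO_E\langle X_1,\dots,X_d,m\rangle^d$ that equals
the $m$th iterate of $\phi$ for each integer $m\geq0$. We also need Strassman's
theorem: a series in $\cO_E\langle m\rangle$ whose reduction is a nonzero polynomial
of degree $c$ has at most $c$ zeros in $\cO_E$.

\begin{lemma}\label{L:position}
Let $b\in\cS$ be nonzero and P-recursive, and let $V_q$ be the $k$-span of the
$\sigma^{qi}b$ with $i\ge0$. Suppose that $V_q=V_1$ for all $q\ge1$. Then there is
an integer $\ell$ such that $\{\sigma^ib: i\in I\}$ spans $V_1$ for every set $I$ of
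$\ell$ nonnegative integers.
\end{lemma}

\begin{proof}
We use the notation of~\eqref{E:rec}. Choose a place of $K$, above an odd prime $p$,
at which $p_0p_r$ has nonzero reduction. In a sufficiently large finite extension
$E$ of the completion there is $\xi\in\cO_E$ such that $(p_0p_r)(\xi+i)$ is a unit
for every $i\in\bZ$. This condition depends only on the residue of $\xi$, so we can
take $\xi$ transcendental over $K$. We embed $K(z)$ in $E$ by $z\mapsto\xi$.

The matrices $M(\xi+i)$ lie in $\GL_r(\cO_E)$, and modulo $p$ they have period $p$
in~$i$. Put $q=p^2\,\#\GL_r(\cO_E/p\cO_E)$ and $M_q(z)=M(z+q-1)\cdots M(z)$. For
$0\le j<q$, the map
\[
(\tau,Y)\longmapsto\bigl(\tau+q/p,\ M_q(\xi+j+p\tau)Y\bigr)
\]
is defined over $\cO_E\langle\tau,Y\rangle$ and is congruent to the identity modulo
$p$. By Poonen's theorem there is a matrix $\Psi_j$ over $\cO_E\langle m\rangle$ with
$\Psi_j(m)=M(\xi+j+qm-1)\cdots M(\xi+j)$ for all integers $m\ge0$. Let $H_j$ be the
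$E$-span of the entries of its first row. The reductions of the elements of
$H_j\cap\cO_E\langle m\rangle$ form a space of polynomials of dimension at most $r$,
so their degrees are at most some $\ell_j$. By Strassman's theorem, every nonzero
element of $H_j$ has at most $\ell_j$ zeros in $\cO_E$.

Suppose that the $\sigma^ib$ with $i\in I$ do not span $V_1$. They are then killed
by a nonzero $k$-linear form $\lambda$ on $V_1$, which we can choose so that all
$y_i=\lambda(\sigma^ib)$ lie in $K(z)$. The vectors $Y_i=(y_i,\dots,y_{i+r-1})^T$
satisfy $Y_{i+1}=M(z+i)Y_i$. Hence $m\mapsto y_{j+qm}$ is given by an element of
$H_j$. This element is nonzero, because the $\sigma^{j+qm}b$ span
$\sigma^jV_q=V_1$. Thus $\#I\le\sum_j\ell_j$, and we can take
$\ell=1+\sum_j\ell_j$.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

The proofs in~\cite{Poorten} and~\cite{CZ} start from the expression of $f$ and $g$
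as exponential polynomials, and the dominant pole argument in~\cite{Dimitrov}
expands $1/g(n)$ in a geometric series of exponentials. A general P-recursive
sequence has no such expression.

Our substitute is easiest to see in an example. Suppose that $2^n-1$ divided $3^n-1$
for all large $n$. Fix a large $L$, and take a nonzero $\Phi\in\bZ[X,Y]$ of degree
about $\sqrt{2L}$ that vanishes at the points $(2^{-i},3^{-i})$ with $0\le i<L$. Up
to a bounded factor, $\Phi(2^n,3^n)$ is then divisible by each of the numbers
$2^{n+i}-1$. These have bounded pairwise common divisors, and their product is much
larger than $|\Phi(2^n,3^n)|$. So $\Phi(2^n,3^n)=0$ for all large $n$, which is
absurd. Auxiliary hypersurfaces of this kind have been used before to bound greatest
common divisors; see~\cite{GP}, and~\cite{Matsuzawa} for orbits of rational maps.

In general, the size of the modulus is measured by $h(\vb(n))$, where $b$ is the
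divisor, and we must first show that this height is large. We begin with an analytic
lemma. It uses the Perron--Kreuser theorem (see~\cite{Perron}
and~\cite[Section~2]{MS}): for every complex P-recursive sequence $b$ that is not
eventually zero, there is $\mu\in\bQ$ such that $\limsup(|b(n)|/n!^{\mu})^{1/n}$ is
finite and positive.

\begin{lemma}\label{L:analytic}
Let $b\neq0$ satisfy~\eqref{E:rec}, and fix an embedding $K\subset\bC$. There are
$\gamma>0$, $\mu\in\bQ$ and $1\le r'\le r$ such that, with
\[
w(n)=\gamma^nn!^{\mu},\qquad \vy(n)=\bigl(b(n+i)/w(n+i)\bigr)_{0\le i<r'},
\]
the following hold.
\begin{itemize}
\item[(i)] $\limsup|\vy(n)|^{1/n}=1$.
\item[(ii)] $\vy(n+1)=A(n)\vy(n)$ for large $n$, where $A(z)$ is a matrix that is
holomorphic in a right half-plane.
\item[(iii)] As $\re z\to\infty$, the matrix $A(z)$ tends uniformly to a matrix
$A_\infty$ of spectral radius at most $1$.
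\end{itemize}
\end{lemma}

\begin{proof}
Choose $\gamma$ and $\mu$ so that $y=b/w$ satisfies $\limsup|y(n)|^{1/n}=1$. For
large $n$, the sequence $y$ is annihilated by
\[
\cL=\sum_{i=0}^r z^{-\kappa}p_i(z)\gamma^i(z+1)^\mu\cdots(z+i)^\mu\,\sigma^i,
\qquad \kappa=\max_i(\deg p_i+i\mu).
\]
The coefficients of $\cL$ are holomorphic for $\re z>0$. As $\re z\to\infty$ they
tend uniformly to those of $\chi(\sigma)$, for some nonzero $\chi\in\bC[X]$. Write
$\chi=\chi_+\chi_-$, where $\chi_-$ is monic of degree $r'$ with all its roots in
$|X|\le1$, and $\chi_+$ has no root in $|X|\le\tau$ for some $\tau>1$.

For $c\geq1$, let $\cB_c$ be the space of series $Q=\sum_{i\ge0}Q_i(z)\sigma^i$ with
$Q_i$ holomorphic for $\re z>c$ and $\|Q\|=\sum_i\tau^i\sup|Q_i|<\infty$. It is a
Banach algebra under the rule $\sigma Q_i(z)=Q_i(z+1)\sigma$. Let $\cB_c'$ be the
subspace of polynomials in $\sigma$ of degree less than $r'$. The map
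\[
\cB_c\oplus\cB_c'\longrightarrow\cB_c,\qquad (Q,P)\longmapsto Q\chi(\sigma)+P,
\]
is bijective, and the norm of its inverse is bounded independently of $c$. Indeed,
$\chi_+(\sigma)$ is invertible, and division with remainder by $\sigma-\lambda$ is
unique and bounded when $|\lambda|<\tau$.

Since $\|\cL-\chi(\sigma)\|\to0$ as $c\to\infty$, the map $(Q,P)\mapsto Q\cL+P$ is
also bijective for large $c$. So we can solve $Q\cL+P=\sigma^{r'}$. By uniqueness
the solutions for different $c$ agree, and $\|\sigma^{r'}-P-\chi_-(\sigma)\|\to0$ as
$c\to\infty$. As $y(n)=O(\tau^n)$, we can apply this identity to $y$, and all the
sums converge absolutely. We obtain $y(n+r')=(Py)(n)$ for large $n$. In particular
$r'\ge1$, and the companion matrix of $\sigma^{r'}-P$ has the required properties.
\end{proof}

The next proof uses an interpolation determinant, in the manner of
Laurent~\cite{Laurent}.

\begin{prop}\label{P:gap}
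Let $R$ be admissible and let $b\in R$ have order $r\ge2$. Then $h(\vb(n))$ is not
$o(n)$.
\end{prop}

\begin{proof}
Suppose that $h(\vb(n))=o(n)$. We use the notation of Lemma~\ref{L:analytic}, and we
let $v_0$ be the place given by the embedding $K\subset\bC$.

\smallskip
\emph{Step 1: parameters.} Put $t=r^7$, and fix $\varepsilon\in(0,1)$ with
\begin{equation}\label{E:eps}
\log(1/\varepsilon)>(t+1)([K:\bQ]+4).
\end{equation}
By Dirichlet's approximation theorem, there is a sequence of integers $q\to\infty$
along which the $q$th power of each eigenvalue of $A_\infty$ tends to $0$ or to $1$.
We can therefore fix $q$ such that, with $B_\infty=(A_\infty^q)^{\otimes7}$, the
matrix $(B_\infty-1)B_\infty$ has spectral radius less than $\varepsilon/4$. We then
fix a norm on $(\bC^{r'})^{\otimes7}$ for which its operator norm is less than
$\varepsilon/4$.

We have $|\vy(n)|\le e^{o(n)}$, and $|\vy(N')|\ge e^{-o(N')}$ along an infinite
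sequence of integers $N'$. For each $\eta>0$ there is a norm in which $A(n)$ has
operator norm at most $e^\eta$ for all large $n$. So the integers
$N=\lfloor N'/2\rfloor$ satisfy
\begin{equation}\label{E:tempered}
|\vy(n)|=e^{o(N)}\quad\text{uniformly for }N\le n\le 2N.
\end{equation}
We let $N$ tend to infinity through these integers, with $\varepsilon$ and $q$
fixed. Put
\[
J=\Bigl\lfloor\frac{\varepsilon N}{16q(t+1)}\Bigr\rfloor,\qquad T=8J,\qquad
T'=(t+1)J,\qquad n_m=N+qm.
\]
Let $\Omega$ be the disc $|\zeta|\le4T'/\varepsilon$. On $\Omega$ we have
$|q\zeta|\le N/4$.

\smallskip
\emph{Step 2: a nonzero determinant.} Consider the $T'\times T$ matrix with entries
\begin{equation}\label{E:entries}
\binom mi\, b(n_m)^{7-j}\,b(n_m+1)^j,
\end{equation}
whose rows are indexed by $0\le m<T'$ and whose columns are indexed by $0\le i<J$
and $0\le j\le7$. Since $r\ge2$, the element $\sigma b/b$ of the fraction field of
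$R$ is not in $k$, and so it is transcendental over $k$. By
Proposition~\ref{P:adm}(i), no nontrivial $K$-linear combination of the
sequences~\eqref{E:entries} vanishes for all large $m$. Such a combination has the
form $P(m)\vb(n_m)^{\otimes7}$ with $\deg P<J$. The vector $\vb(n_m)^{\otimes7}$
satisfies a system as in Lemma~\ref{L:gaps} for $m\geq 0$, of size $t$ and of degree
$e$ independent of $N$. For large $N$ we have $t(J+te+1)\le T'$, so the matrix has
rank~$T$.

Let $\Delta$ be a nonzero $T\times T$ minor, with set of rows $\cM$, and put
\[
\Delta_v=|\Delta|_v\prod_{m\in\cM}|\vb(n_m)|_v^{-7}.
\]
Then $\Delta_v\le1$ at the finite places and $\Delta_v\le T!\,2^{TT'}$ at the
infinite ones. By the product formula,
$\sum_v\omega_v\log\Delta_v=-7\sum_{m\in\cM}h(\vb(n_m))=o(N^2)$. Hence
\begin{equation}\label{E:lower}
\log\Delta_{v_0}\ge-[K:\bQ]\,TT'-o(N^2).
\end{equation}

\smallskip
\emph{Step 3: a norm on sequences.} Define monic polynomials $\chi_l$ of degree $l$
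by
\[
\chi_{2i}=(X^2-X)^i,\qquad \chi_{2i+1}=X(X^2-X)^i.
\]
For a sequence $\varphi(m)$ with values in a normed space, put
\[
c_l(\varphi)=(\chi_l(\sigma)\varphi)(0),\qquad
\|\varphi\|=\max_{0\le l<T'}\varepsilon^{-\lfloor l/2\rfloor}|c_l(\varphi)|.
\]
The norm depends only on $\varphi(0),\dots,\varphi(T'-1)$. We have
$c_l(m\varphi)=((X\chi_l')(\sigma)\varphi)(0)$, and
\[
X\chi_{2i}'=2i\chi_{2i}+i\chi_{2i-1},\qquad
X\chi_{2i+1}'=(2i+1)\chi_{2i+1}+i\chi_{2i}+i\chi_{2i-1}.
\]
It follows that $\|m\varphi\|\le(2T'/\varepsilon)\|\varphi\|$. This has two
consequences. First, for $i<J$,
\begin{equation}\label{E:binom}
\Bigl\|\binom mi\varphi\Bigr\|\le\frac{(3T'/\varepsilon)^i}{i!}\|\varphi\|
\le e^{3T'}\varepsilon^{-J}\|\varphi\|.
\end{equation}
Second, if $E(\zeta)$ is a linear map that depends holomorphically on
$\zeta\in\Omega$, then its Taylor expansion and Cauchy's inequalities give
\begin{equation}\label{E:mult}
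\|E\varphi\|\le2\sup_\Omega|E|\cdot\|\varphi\|.
\end{equation}

\smallskip
\emph{Step 4: the upper bound.} The sequence $Y(m)=\vy(n_m)^{\otimes7}$ satisfies
$Y(m+1)=B(m)Y(m)$, where
\[
B(\zeta)=\bigl(A(N+q\zeta+q-1)\cdots A(N+q\zeta)\bigr)^{\otimes7}.
\]
Thus $(\sigma^2-\sigma)Y=EY$ with $E(\zeta)=(B(\zeta+1)-1)B(\zeta)$. By Step~1, we
have $|E|\le\varepsilon/4$ on $\Omega$ for large $N$. Since $c_{l+2}(Y)=c_l(EY)$,
the bound~\eqref{E:mult} gives
\[
\|Y\|\le\max\bigl(|Y(0)|,\ |Y(1)|,\ \tfrac12\|Y\|\bigr).
\]
So $\|Y\|\le e^{o(N)}$ by~\eqref{E:tempered}.

Let $\psi_{ij}(m)$ be the entry~\eqref{E:entries} divided by $w(n_m)^7$. The numbers
$b(n)/w(n)$ and $b(n+1)/w(n)$ are the first coordinates of $\vy(n)$ and of
$\gamma(n+1)^\mu A(n)\vy(n)$. Hence $\psi_{ij}(m)=\binom mi\lambda_j(m)Y(m)$, where
$\lambda_j(\zeta)$ is a linear form that is holomorphic and of norm at most
$N^{O(1)}$ on $\Omega$. By~\eqref{E:binom} and~\eqref{E:mult},
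\[
|c_l(\psi_{ij})|\le e^{3T'+o(N)}\,\varepsilon^{\lfloor l/2\rfloor-J}
\qquad(0\le l<T').
\]
The relations $X\chi_{2i}=\chi_{2i+1}$ and $X\chi_{2i+1}=\chi_{2i+2}+\chi_{2i+1}$
show that $X^m$ is a sum of at most $2^m$ polynomials $\chi_l$ with $l\le m$,
repetitions allowed. So the row $(\psi_{ij}(m))_{i,j}$ is a sum of at most $2^{T'}$
rows $(c_l(\psi_{ij}))_{i,j}$. Expand the determinant by multilinearity. A nonzero
term involves $T=8J$ distinct indices $l$, and for these
$\sum\lfloor l/2\rfloor\ge16J^2-4J$. Therefore
\[
\bigl|\det(\psi_{ij}(m))_{m\in\cM}\bigr|\le
2^{TT'}\,T!\,e^{3TT'+o(N^2)}\,\varepsilon^{8J^2-4J}.
\]
Since $r'\le r$, we also have
$|\vb(n_m)|_{v_0}/w(n_m)\ge N^{-O(1)}|\vy(n_m)|\ge e^{-o(N)}$. Thus
\[
\log\Delta_{v_0}\le4TT'-8J^2\log(1/\varepsilon)+o(N^2).
\]
Here $TT'=8(t+1)J^2$, and $J/N$ tends to a positive constant. In view
of~\eqref{E:eps}, this contradicts~\eqref{E:lower}.
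\end{proof}

We can now carry out the divisibility argument. We call two elements of an
admissible ring \emph{coprime} if no prime ideal of height one contains both.

\begin{prop}\label{P:key}
Let $R$ be admissible, let $a,b\in R$ be coprime, and let $g$ be a nonzero element
of $bR$. Suppose that, for some large $n_0$ and every $\varepsilon>0$, the numbers
\[
a(n)/b(n),\qquad n_0\le n\le N,\quad g(n)\ne0,
\]
have a common denominator of size $\exp(O(N^{1+\varepsilon}))$. Then
$\sigma^sb\in kb$ for some $s\ge1$, and $b$ is a unit of $R$.
\end{prop}

\begin{proof}
If $\sigma^sb\in kb$, then $bR$ is a nonzero $\sigma^s$-stable ideal, and $b$ is a
unit by Proposition~\ref{P:adm}(i). So only the first assertion needs proof.

Define $V_q$ as in Lemma~\ref{L:position}, and choose $s$ with $\dim V_s$ minimal.
Then $V_{sq}=V_s$ for all $q$. Replace $R,a,b,g$ by their images under the injective
map $\rho_{s,0}$. The hypotheses are preserved, Lemma~\ref{L:position} now applies to
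$b$, and we must show that the order $r$ of $b$ is $1$. By Proposition~\ref{P:gap},
it is enough to prove that $h(\vb(N))=o(N)$.

\smallskip
\emph{Step 1: fixed data.} Choose generators $x_1=1$, $x_2=a$, $x_3=b$,
$x_4,\dots,x_t$ of the $k$-algebra $R$ whose span is $\sigma$-stable. Let $R_d$ be
the $k$-span of their monomials of degree $d$. Then $R_d\subseteq R_{d+1}$ and
$\sigma R_d=R_d$. Choose finitely many forms $Q_l\in k[X_1,\dots,X_t]$ that generate
the ideal of homogeneous relations among the $x_i$. After clearing denominators and
enlarging $K$ and $n_0$, we have, for all $n\ge n_0$,
\[
\vx(n)\in K^t,\qquad Q_l(n,\vx(n))=0,\qquad
\delta(n)\vx(n+1)=A(n)\vx(n),\qquad \delta(n)\neq0,
\]
where $\delta$, the entries of $A$ and the coefficients of the $Q_l$ lie in
$\cO_K[z]$. We also arrange that~\eqref{E:rec} holds and that $(p_0p_r)(n)\ne0$ for
$n\ge n_0$. Note that $h(\vx(n))=O(n\log n)$.

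Let $\mathfrak a=aR+bR$. The graded ring $\bigoplus_dR_d$ is Noetherian, so its
ideal $\bigoplus_d(\mathfrak a\cap R_d)$ is finitely generated. Hence there is a
constant $\kappa$ such that
\begin{equation}\label{E:kappa}
\mathfrak a\cap R_d\subseteq aR_{d+\kappa}+bR_{d+\kappa}\qquad\text{for all }d.
\end{equation}

Let $L$ be a large integer. All implied constants below are independent of $L$ and
$N$. Call a polynomial in $\cO_K[z]$ \emph{moderate} if its degree is $L^{O(1)}$ and
all conjugates of its coefficients have absolute value at most $\exp(L^{O(1)})$.
Products of $L^{O(1)}$ moderate polynomials are moderate, and so are determinants of
size $L^{O(1)}$ with moderate entries. We will use these two facts a bounded number
of times.

\smallskip
\emph{Step 2: the auxiliary sequence.} Let $\nu$ be the Krull dimension of $R$. Then
$\dim_kR_d\ge d^\nu/\nu!$. Since $a$ and $b$ are coprime, the ring $R/\mathfrak a$
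is zero or has Krull dimension at most $\nu-2$. So $\mathfrak a\cap R_d$ has
codimension $O(d^{\nu-2})$ in $R_d$, and each $\sigma^i(\mathfrak a\cap R_d)$ has
the same codimension. For a suitable $d=O(\sqrt L)$ we therefore have
\begin{equation}\label{E:meet}
\bigcap_{0\le i<L}\sigma^i(\mathfrak a\cap R_d)\ne0.
\end{equation}

For $0\le i<L$, put $\delta_i(z)=\delta(z)\cdots\delta(z+i-1)$. Iterating the system
gives linear forms $a_i,b_i$ with moderate coefficients such that
\[
\delta_i(n)a(n+i)=a_i(n,\vx(n)),\qquad \delta_i(n)b(n+i)=b_i(n,\vx(n))
\qquad(n\ge n_0).
\]
Fix monomials of degree $d$ whose values at $\vx$ form a basis of $R_d$. Consider
the identities
\begin{equation}\label{E:system}
X_1^{\kappa+1}\Phi=U_ia_i+U_i'b_i+\sum_lW_{il}Q_l\qquad(0\le i<L)
\end{equation}
between forms of degree $d+\kappa+1$, in which $\Phi$ is an unknown combination of
the fixed monomials and $U_i,U_i',W_{il}$ are unknown forms. This is a homogeneous
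linear system of size $L^{O(1)}$ with moderate entries. By~\eqref{E:kappa}
and~\eqref{E:meet}, it has a solution over $k$ with $\Phi\ne0$. By Cramer's rule its
solution space has a basis whose nonzero coordinates are minors, up to sign. So
there is a solution with $\Phi\ne0$ in which all coefficients are moderate.

Put $\phi(n)=\Phi(n,\vx(n))$. By the choice of the monomials, $\phi$ is not
eventually zero. For $n\ge n_0$ and $0\le i<L$, the identity~\eqref{E:system} gives
\begin{equation}\label{E:divisible}
\phi(n)=\delta_i(n)\bigl(U_i(n,\vx(n))\,a(n+i)+U_i'(n,\vx(n))\,b(n+i)\bigr).
\end{equation}

\smallskip
\emph{Step 3: general position.} Let $\ell$ be given by Lemma~\ref{L:position}. For
$i<L$, the number $p_r(n)\cdots p_r(n+i-1)\,b(n+i)$ is a linear form in $\vb(n)$
with moderate coefficients. Any $\ell$ of these forms have rank $r$ over $K(z)$. For
each of the at most $L^\ell$ sets $I\subseteq\{0,\dots,L-1\}$ of size $\ell$, choose
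a nonzero $r\times r$ minor of the corresponding forms, and let $\Delta$ be the
product of all these minors. Then $\Delta$ is nonzero and moderate. By Cramer's
rule, for each such $I$ there are vectors $P_{I,i}$ of moderate polynomials with
\begin{equation}\label{E:span}
\Delta(n)\vb(n)=\sum_{i\in I}P_{I,i}(n)\,b(n+i)\qquad(n\ge n_0).
\end{equation}

\smallskip
\emph{Step 4: the product formula.} Apply Lemma~\ref{L:gaps} to $\Delta(n)\phi(n)$,
taking for $\vy(n)$ the vector of monomials of degree $d$ in $\vx(n)$. We find a
constant $C\ge1$ such that, for every $N\ge n_0$, there is an integer $n$ with
\[
N\le n\le N+L^C,\qquad \Delta(n)\phi(n)\ne0.
\]
Suppose that $L^C\le\sqrt N$, so that $n+L\le2N$. Put
\[
\Gamma_v=\max\bigl(\{1\}\cup\{|a(m)/b(m)|_v: N\le m\le2N,\ g(m)\neq0\}\bigr).
\]
Using the hypothesis at the finite places and~\eqref{E:height} at the infinite ones,
we get $\sum_v\omega_v\log\Gamma_v=O(N^{1+\varepsilon})$ for every $\varepsilon>0$.

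Let $I_0$ be the set of $0\le i<L$ with $g(n+i)\ne0$, and let $L'=\#I_0$. Beyond a
fixed point, a run of zeros of $g$ is shorter than the order of $g$, so $L'\gg L$.
Since $g\in bR$, we have $b(n+i)\neq0$ for $i\in I_0$. Put $\Theta_v=N^{L^C}$ for
infinite $v$ and $\Theta_v=1$ for finite $v$. If the constant $C$ was chosen large
enough, then~\eqref{E:divisible} and~\eqref{E:span} give
\begin{align}
|\phi(n)|_v&\le\Theta_v\Gamma_v\,|\vx(n)|_v^{d+\kappa}\,|b(n+i)|_v
&&(i\in I_0),\label{E:one}\\
|\Delta(n)|_v\,|\vb(n)|_v&\le\Theta_v\max_{i\in I}|b(n+i)|_v
&&(I\subseteq I_0,\ \#I=\ell).\label{E:two}
\end{align}
For each $v$, arrange the numbers $|b(n+i)|_v$ with $i\in I_0$ in increasing order.
Bound the first $\ell$ of them from below by~\eqref{E:one}, and the others
by~\eqref{E:two}. This gives
\[
\prod_{i\in I_0}|b(n+i)|_v\ \ge\
\left(\frac{|\phi(n)|_v}{\Theta_v\Gamma_v|\vx(n)|_v^{d+\kappa}}\right)^{\ell}
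\left(\frac{|\Delta(n)|_v\,|\vb(n)|_v}{\Theta_v}\right)^{L'-\ell}.
\]
Take logarithms and sum with the weights $\omega_v$. The nonzero numbers $b(n+i)$,
$\phi(n)$ and $\Delta(n)$ contribute nothing, by the product formula. We are left
with
\[
(L'-\ell)\,h(\vb(n))\le L'L^C\log N+O\bigl(\sqrt L\,N\log N+N^{1+\varepsilon}\bigr).
\]
By~\eqref{E:height}, we have $h(\vb(N))\le h(\vb(n))+O(L^C\log N)$. Hence
\[
h(\vb(N))=O\Bigl(L^C\log N+\frac{N\log N}{\sqrt L}+\frac{N^{1+\varepsilon}}{L}\Bigr).
\]
With $L=\lfloor N^{1/(2C)}\rfloor$ and $\varepsilon=1/(4C)$, the right side is
$o(N)$, as required.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{T:main}}]
The bound for denominators in Section~\ref{S:prec} shows that (i) implies (ii), and
(ii) clearly implies (iii).

Assume (iii). In proving (i) we may ignore finitely many $n$, and we may treat the
residue classes modulo any fixed integer separately. By
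Proposition~\ref{P:adm}(ii), we can thus assume that $f$ and $g$ lie in an
admissible ring $R$. If one of them is zero in $R$, we take $u=0$. Otherwise let
$c=f/g$ in the fraction field of $R$, and write $\operatorname{div}(c)=Z-P$, where
$Z$ and $P$ are effective divisors without common component.

The class group is finite and $R$ is integrally closed, so there are $e\ge1$ and
$b\in R$ with $\operatorname{div}(b)=eP$. The element $a=c^eb$ has divisor $eZ$.
Hence $a\in R$, and $a$ and $b$ are coprime. Since $\operatorname{div}(g)\ge P$, we
also have $g^e\in bR$. The identity $ag^e=bf^e$ shows that
$a(n)/b(n)=(f(n)/g(n))^e$ for all large $n$ with $g(n)\neq0$. For $n\le N$ these
numbers have the common denominator $D_N^e$. Proposition~\ref{P:key}, applied to
$a$, $b$ and $g^e$, shows that $b$ is a unit. Thus $P=0$ and $c\in R$. So $c$ is a
P-recursive sequence with $f(n)=g(n)c(n)$ for all large $n$, which proves (i).

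Finally, suppose that the quotients lie in a finitely generated subring of $\Qb$.
Then only finitely many primes divide the numbers $D_N$. Each quotient $f(n)/g(n)$
has height $O(n\log n)$, so each of these primes contributes $O(N\log N)$ to
$\log D_N$. Thus (ii) holds.
\end{proof}

\section{Quotients of G-functions and of algebraic series}\label{S:appl}

If the series $H$ in Conjecture~\ref{C:dim} has finite height, then
$\log D_N=O(N)$. Part (i) of the conjecture is therefore a special case of
Theorem~\ref{T:main}.

\begin{cor}\label{C:G}
If the Hadamard quotient of two G-functions has finite height, then it is a
G-function.
\end{cor}

For the other two parts we must pass from D-finiteness to algebraicity. We use two
known results. By theorems of the Chudnovskys and Katz, the minimal differential
operator over $\Qb(x)$ of a G-function has at worst a regular singularity at $0$,
with rational exponents~\cite{Andre,DGS}. By Andr\'e's
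theorem~\cite[VIII.1.3]{Andre}, a power series whose derivative is algebraic and
whose coefficients lie in a finitely generated subring of $\Qb$ is algebraic. The use
of the latter to remove rational linear factors was pointed out
in~\cite[1.5]{Dimitrov}.

\begin{theorem}\label{T:alg}
Parts {\rm(ii)} and {\rm(iii)} of Conjecture~\ref{C:dim} hold.
\end{theorem}

\begin{proof}
By Eisenstein's theorem, $f(n)$ and $g(n)$ have height $O(n)$, and hence so does
$u(n)$. In part (ii) only finitely many places contribute to the height of
$(1,u(0),\dots,u(N))$, so $H$ has finite height. Thus $H$ is a G-function in both
parts, by Corollary~\ref{C:G}. Put $\theta=x\,d/dx$.

We first show that $P(\theta)H$ is algebraic for some nonzero $P\in\Qb[z]$. Let
$\cA\subset\cS$ be the $k$-span of the coefficient sequences of algebraic series. It
is stable under $\sigma^{\pm1}$ and under multiplication by $\beta^n$ for
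$\beta\in\Qb^*$. Write $g(n)=\sum_jg_j(n)\beta_j^n$ for large $n$, with
$g_j\in\Qb[z]$ and $\beta_j\in\Qb^*$. Let $\Lambda$ be the group algebra over $k$ of
the group generated by the $\beta_j$. We write $[\beta]$ for its basis elements and
set $\sigma[\beta]=\beta[\beta]$. Then $\Lambda$ acts on $\cS/\cA$, compatibly with
$\sigma$, if we let $[\beta]$ multiply by $\beta^n$.

The shifts of $u$ span a finite-dimensional subspace $V$ of $\cS/\cA$, with
$\sigma V=V$. Its annihilator $I\subseteq\Lambda$ is therefore a $\sigma$-stable
ideal. Let $\tilde g=\sum_jg_j[\beta_j]$, and let $r$ be the order of $u$. Since
$gu\in\cA$, the ideal $I$ contains
$\tilde g\cdot\sigma\tilde g\cdots\sigma^{r-1}\tilde g$, which is nonzero because $g$
never vanishes. Choose a nonzero $\lambda=\sum_\beta\lambda_\beta[\beta]\in I$ with
as few terms as possible. After multiplying by a unit, we may assume that
$\lambda_1=1$. Then $\sigma\lambda-\lambda$ has fewer terms, so it is zero, and
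$\beta\lambda_\beta(z+1)=\lambda_\beta(z)$ for all $\beta$. For a nonzero rational
function $\lambda_\beta$ this forces $\beta=1$. Thus $\lambda=1$, so $V=0$ and
$u\in\cA$. Clearing denominators gives the polynomial $P$, since $\theta$ preserves
algebraicity.

Next, let $Y$ be a G-function such that $(\theta-\alpha)Y$ is algebraic for some
$\alpha\in\Qb\setminus\bQ$. Write the minimal operator of $Y$ as
$\cL=\cL_1(\theta-\alpha)+c(x)$ with $c\in\Qb(x)$. Then $c(x)Y$ is algebraic. If
$c=0$, then $\cL$ annihilates $x^\alpha$, which contradicts the rationality of its
exponents. So $Y$ is algebraic. Applying this repeatedly, we can remove from $P$ all
its irrational roots. Taking the remaining polynomial monic proves (iii).

Finally, let $Y$ have coefficients in a finitely generated subring of $\Qb$, and
suppose that $(\theta-i/j)Y$ is algebraic, with $i\in\bZ$ and $j\ge1$. Then the
Laurent series $x^{-i}Y(x^j)$ has an algebraic derivative. After removing its polar
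part we can apply Andr\'e's theorem, and so $Y$ is algebraic. Under the hypothesis
of (ii) we can thus remove the rational roots of $P$ as well, and $H$ is algebraic.
\end{proof}

Proposition~\ref{P:key} also describes the P-recursive divisors of factorials.

\begin{cor}
Let $g$ be a P-recursive sequence of nonzero integers. Suppose that, for some fixed
integer $c\geq1$, the number $g(n)$ divides $(cn)!$ for all large $n$. Then there is
$s\geq1$ such that, on each residue class modulo $s$, the ratio $g(n+s)/g(n)$ is
eventually a rational function of $n$.
\end{cor}

\begin{proof}
By Proposition~\ref{P:adm}(ii), we may pass to residue classes and assume that $g$
lies in an admissible ring. The numbers $1/g(n)$ with $n\le N$ have a common
denominator of size $\exp(O(N\log N))$. Apply Proposition~\ref{P:key} with $a=1$ and
$b=g$ on each class, and take a common multiple of the resulting moduli.
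\end{proof}

The exponent $1+\varepsilon$ in Theorem~\ref{T:main} cannot be raised to $2$.

\begin{example}
Let $f(n)=1$ and $g(n)=2^{n+1}-1$. Then $D_N$ divides $g(0)\cdots g(N)$, so
$\log D_N=O(N^2)$. However,
\[
\sum_{n\ge0}\frac{x^n}{2^{n+1}-1}=\sum_{j\ge1}\frac1{2^j-x}
\]
has infinitely many poles, so it is not D-finite.
\end{example}

Our proof uses divisibility at many nearby indices at once, so it gives no
information about a sparse set of indices. The theorem of Corvaja and
Zannier~\cite{CZ} suggests the following statement, which we leave open.

\begin{conjecture}
Let $f$ and $g$ be P-recursive sequences of integers, with $g(n)\ne0$ for all $n$.
If $g(n)$ divides $f(n)$ for infinitely many $n$, then $f/g$ is P-recursive along
some infinite arithmetic progression.
\end{conjecture}

\end{document}
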